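# Global nonlinear stability of expanding incompressible drops

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A drop of incompressible perfect fluid in vacuum, without gravity or surface tension, is a family of embeddings $X(t,\cdot)$ of the closed unit ball $\bar B\subset\mathbb R^n$, $n\ge2$, with
$$X_{tt}=-(\nabla X)^{-T}\nabla p,\qquad \partial_t\det\nabla X=0,\qquad p|_{\partial B}=0. \tag{1}$$
Here $\nabla X$ has columns $\partial_iX$, and the velocity is $u=X_t\circ X^{-1}$. The *affine* solutions are
$$X=A(t)y,\qquad p^\circ=\tfrac\lambda2(1-|y|^2),\qquad \det A=1,\qquad \ddot A=\lambda\operatorname{cof}A.$$

Roberts, Shkoller and Sideris classified them for $n=2$. Apart from equilibria, rigid rotations and the stable manifolds of the rotations, they all grow linearly as $t\to\infty$. The basic question left open is whether these solutions of an ODE govern nearby solutions of the Euler equations. We prove that they do, for all time.

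### Previous results

The references are from memory.

* **Affine motion** goes back to Dirichlet, Riemann and Ovsyannikov. Sideris (2017) treated $n=3$, and Rosevear–Sottile–Wong treated general $n$. Ovsyannikov's school studied the linearized stability of stretching ellipses.
* **For compressible gases**, expanding affine motions are globally stable (Hadžić–Jang 2018; Shkoller–Sideris 2019). The mechanism is expansion in every direction. An incompressible drop cannot do this: its thickness tends to zero and its boundary curvature tends to infinity.
* **For incompressible drops**, the general theory is local in time (Lindblad; Coutand–Shkoller; Shatah–Zeng; Ifrim–Pineau–Tataru–Taylor). In Sobolev spaces it needs the Taylor sign condition (Ebin). Smooth surfaces can self-intersect in finite time (Castro–Córdoba–Fefferman–Gancedo–Gómez-Serrano; Coutand–Shkoller).
* **Global theorems for water waves** (Wu; Germain–Masmoudi–Shatah; Ionescu–Pusateri; Alazard–Delort; Ifrim–Tataru) use dispersion on an unbounded, nearly flat surface.

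To my knowledge, no solution of (1) was known to be globally stable, even under analytic irrotational perturbations in the plane.

### New results

Let $\sigma_1\ge\dots\ge\sigma_n$ denote singular values. Call an affine motion **sheet-forming** if $\sigma_{n-1}(A(t))\ge ct$ for $t\ge1$, with $c>0$. This is an open condition on its data (Lemma 1). It holds for:

* every planar affine motion that is unbounded as $t\to\infty$, by the classification above;
* every nonconstant irrotational affine motion in the plane;
* every nonconstant irrotational affine motion in $\mathbb R^3$ with $\det\nabla u\le0$ initially, hence for every such motion in at least one time direction.

Fix a sheet-forming $A$. Prescribe
$$(X,X_t)|_{t=1}=(A(1)y+f_0,\ \dot A(1)y+f_1),$$
with divergence-free initial velocity. We do not require $\det\nabla X=1$. For an integer $r\ge2$, consider the following conclusions.

1. Problem (1) has a solution $X\in C^2([1,\infty);C^r(\bar B))$, and $X(t,\cdot)$ is an embedding for every $t$.
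2. For all $t\geq 1$,
$$t^{-1}\|X-Ay\|_{C^r}+\|X_t-\dot Ay\|_{C^r}+t^{n+2}\|p-p^\circ\|_{C^r}\le C\varepsilon .$$
3. $X=tW_0+W_1+O(t^{-1})$ in $C^r$. The limit shape $W_0(\bar B)$ is an embedded $(n-1)$-disc. At time $t$ the drop lies within $Ct^{1-n}$ of an embedded $(n-1)$-disc.

**Theorem A (arbitrary vorticity).** Fix $r$ and a complex neighbourhood of $\bar B$. Suppose $f_0,f_1$ extend holomorphically to it and are bounded there by a sufficiently small $\varepsilon$. Then 1–3 hold, with $X$ analytic in $y$. No sign condition on the pressure is needed.

**Theorem B (finite smoothness).** Suppose $A$ is irrotational. For each $r$ there is an integer $M$ such that 1–3 hold whenever the initial velocity is irrotational and $\varepsilon=\|(f_0,f_1)\|_{C^M}$ is sufficiently small. If the data are also $C^\infty$, the solution is $C^\infty$ in $y$.

**Theorem C (all nearby shapes occur).** Let $\gamma^\circ$ be a linear parametrization of the flat disc $\lim t^{-1}A(t)\bar B$ by the unit ball of $\mathbb R^{n-1}$. Let $\gamma$ be real analytic and $\varepsilon$-close to $\gamma^\circ$ on a fixed complex neighbourhood, with $\varepsilon$ small. Then the image of $\gamma$ is the limit shape of an analytic solution satisfying 1–3. This solution can be taken irrotational if $A$ is.

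Thus the affine motions are stable, but perturbations need not become affine again. I make no claim about bounded affine motions, limits of rank below $n-1$, MHD, or rotational perturbations of finite smoothness.

### Method

After a projective change of variables and a suitable relabelling of particles, the only singularity at $t=\infty$ is a degenerating Dirichlet problem for the pressure. We measure regularity by orthogonal polynomials on the ball. In these norms that problem is uniformly solvable, however thin the drop is. This gives Theorems A and C. Theorem B follows by adding the frequencies of the data in successive bands.

Several ingredients are borrowed:

* Polynomial solvability of the Dirichlet problem on ellipsoids is classical. The related invariance of polynomial spaces is used for rotating fluids by Backus–Rieutord and Colin de Verdière–Vidal.
* Serre used projective transformations in gas dynamics.
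* Shrinking analytic norms go back to Ovsyannikov, Nirenberg and Nishida.
* The good unknown is due to Alinhac, and was used for water waves by Lannes.
* Deducing finite-smoothness results from quantitative analytic ones is an idea of Moser and Zehnder.

## 2. Compactifying time

Set
$$s=1/t,\qquad \delta=s^n,\qquad W(s,y)=sX(1/s,y),\qquad p=s^{n+2}q.$$
Then $X_t=W-sW_s$ and $X_{tt}=s^3W_{ss}$. So (1) becomes, for $0<s\le1$,
$$W_{ss}=-\delta(\nabla W)^{-T}\nabla q,\qquad \partial_s(\delta^{-1}\det\nabla W)=0,\qquad q|_{\partial B}=0. \tag{2}$$
Write $\det''$ for the second differential of the determinant. The matrix $\mathcal A(s)=sA(1/s)$ has determinant $\delta$ and satisfies
$$\mathcal A''=\frac{\delta''-\det''(\mathcal A)[\mathcal A',\mathcal A']}{|\operatorname{cof}\mathcal A|^2}\operatorname{cof}\mathcal A. \tag{3}$$

**Lemma 1.** (a) $A$ is sheet-forming if and only if $\mathcal A$ extends smoothly to $[0,1]$ with $\mathcal A(0)$ of rank $n-1$. This is an open condition.

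(b) A nonconstant irrotational affine motion is sheet-forming if the symmetric matrix $\nabla u(1)$ is nonnegative on some hyperplane.

*Proof.* (a) Suppose $A$ is sheet-forming. Since $|\dot A|$ is constant, $|\mathcal A|\le C$ and $|\mathcal A'|\le C/s$. At a given $s$, choose orthonormal frames in which $\mathcal A=\operatorname{diag}(\sigma_i)$, and write $\mathcal A'=(c_{ij})$. Then $\sigma_i\simeq1$ for $i<n$, and $\sigma_n\simeq s^n$.

The skew parts of $\mathcal A^T\mathcal A'$ and $\mathcal A'\mathcal A^T$ are conserved. Hence $c_{in},c_{ni}=O(1)$ for $i<n$. The identity $\sum c_{ii}/\sigma_i=n/s$ gives $c_{nn}=O(s^{n-1})$. Therefore
$${\det}''(\mathcal A)[\mathcal A',\mathcal A']=\sum_{i\ne j}(c_{ii}c_{jj}-c_{ij}c_{ji})\prod_{k\ne i,j}\sigma_k=O(1).$$
So $\mathcal A''$ is bounded, and $\mathcal A,\mathcal A'$ have limits at $0$. Equation (3) is a smooth ODE wherever $\operatorname{cof}\mathcal A\neq0$. This gives the smooth extension and openness. The converse is immediate.

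(b) Here $\lambda=|\dot AA^{-1}|^2/|A^{-1}|^2>0$. So $\frac{d^2}{dt^2}|Ay|\ge\lambda|y|^2/|Ay|>0$ for $y\neq0$. For $y$ in a certain hyperplane, $\frac d{dt}|Ay|\ge0$ at $t=1$. Hence $|Ay|\ge ct|y|$ on that hyperplane. ∎

Part (b) applies always when $n=2$, and when $\det\nabla u(1)\le0$ for $n=3$.

### Moving labels

Let $v(s,y)$ be divergence free and tangent to $\partial B$, with flow $\chi$. Write $W=\Phi\circ\chi$ and $W_s=U\circ\chi$, and express $q$ in the new labels. Define
$$D=\partial_s+v\cdot\nabla,\qquad \mathsf d=\operatorname{diag}(\delta,\dots,\delta,1),\qquad \nabla_\delta=\mathsf d\nabla,$$
$$N=\delta^{-1}(\nabla\Phi)\mathsf d=(\partial_1\Phi,\dots,\partial_{n-1}\Phi,\delta^{-1}\partial_n\Phi),\qquad J=\det N,\qquad \Gamma=JN^{-1}N^{-T}.$$
Then $\det\nabla\Phi=\delta J$ and $\operatorname{cof}\nabla\Phi=JN^{-T}\mathsf d$. For any pair $(\Phi,U)$ put
$$\kappa=\operatorname{cof}\nabla\Phi:\nabla U-\delta'J,\qquad \mathcal F=-N^{-T}\nabla_\delta q, \tag{4}$$
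where $q$ solves
$$\nabla_\delta\cdot(\Gamma\nabla_\delta q)={\det}''(\nabla\Phi)[\nabla U,\nabla U]-\delta''J,\qquad q|_{\partial B}=0. \tag{5}$$

If $DU=\mathcal F$ and $D\Phi=U-b$, then
$$\delta\,DJ=\kappa-\operatorname{cof}\nabla\Phi:\nabla b,\qquad D\kappa=-{\det}''(\nabla\Phi)[\nabla U,\nabla b]-\delta'DJ. \tag{6}$$
To see this, note that $\operatorname{div}v=0$ gives $D\det\nabla\Psi=\operatorname{cof}\nabla\Psi:\nabla D\Psi$ for every map $\Psi$. Take $\Psi=\Phi+\tau U$ and compare the coefficients of $\tau^0$ and $\tau^1$. Then use Piola's identity in the form $\operatorname{cof}\nabla\Phi:\nabla\mathcal F=-\nabla_\delta\cdot(\Gamma\nabla_\delta q)$.

We call $(\Phi,U,v)$ a **chart** if
$$D\Phi=U,\qquad DU=\mathcal F,\qquad \kappa=0. \tag{7}$$
We allow $v$ to jump in time. By (6), a chart gives a solution of (2). The same computation shows that if (7) holds with some $q$ vanishing on $\partial B$, then that $q$ solves (5). Every chart satisfies Kelvin's identity
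$$(\partial_s+\operatorname{Lie}_v)(U\cdot d\Phi)=d\big(\tfrac12|U|^2-\delta q\big). \tag{8}$$

## 3. A calculus that is uniform in the thickness

On either $B$ or $\partial B$, let $\mathcal P_k$ be the polynomials of degree at most $k$. Let $f_k$ be the $L^2$ component of $f$ in $\mathcal V_k=\mathcal P_k\ominus\mathcal P_{k-1}$. Let $\Lambda$ act on $\mathcal V_k$ as $k+2$ on the ball and as $k+1$ on the sphere. For $0\le\rho\le1$ and $r\ge0$, define $E^r_\rho$ by the norm
$$\|f\|_{\rho,r}=\|e^{\rho\Lambda}\Lambda^rf\|_{L^2}.$$
We use freely that $\|f\|_{\rho/2,r+j}\le C_j\rho^{-j}\|f\|_{\rho,r}$. Write $\langle k\rangle=1+|k|$ and $y=(y',y_n)$.

We need the following operators.

* $\bar f(y')$ is the average of $f$ over the vertical chord of $B$ above $y'$.
* $Tf$ is defined by $\partial_nTf=f$ and $\overline{Tf}=0$.
* $Sf$ is defined by $\partial_nSf=f-\bar f$ and $Sf|_{\partial B}=0$.
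* $Q$ is the orthogonal projection of $L^2(B)^n$ onto $\nabla_\delta H_0^1$, and $P=1-Q$.
* For $\psi$ on $\partial B$, $\mathcal E\psi=P\nabla_\delta\psi^{\rm ext}$, for any extension $\psi^{\rm ext}$. Equivalently, $\mathcal E\psi=\nabla_\delta\phi^0$, where $\phi^0$ is the extension with $\nabla_\delta\cdot\nabla_\delta\phi^0=0$.

**Lemma 2.** In (a)–(c) the constants are independent of $\rho$ and of $\delta\in(0,1]$.

(a) $\|fg\|_{\rho,r}\le C(\|f\|_{\rho,n+2}\|g\|_{\rho,r}+\|f\|_{\rho,r}\|g\|_{\rho,n+2})$.

(b) $\|\nabla f\|_{\rho,r}\le C\rho^{-1}\|f\|_{\rho,r+1}$ and $\|f|_{\partial B}\|_{\rho,r}\le C\rho^{-1}\|f\|_{\rho,r+1/2}$. Both left sides are also at most $C\|f\|_{\rho,r+3}$.

(c) Averaging, $S$ and $T$ are bounded on $E^r_\rho$. The operators $P,Q,\mathcal E$ commute with $\Lambda$, and $\|\mathcal E\psi\|_{\rho,r}\le C\|\psi\|_{\rho,r+1/2}$.

(d) For integers $r$, $\|f\|_{0,2r}\le C\|f\|_{C^{2r}}$ and $\|f\|_{C^r}\le C\|f\|_{0,3r+n+1}$. Bounded holomorphic functions on a fixed complex neighbourhood of $\bar B$ embed in $E^r_\rho$ for some $\rho>0$. Conversely, elements of $E^r_\rho$ with $\rho>0$ are analytic on $\bar B$.

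*Proof.* If an operator and its adjoint both map every $\mathcal P_k$ into $\mathcal P_{k+j}$, then it maps $\mathcal V_k$ into $\bigoplus_{|l-k|\le j}\mathcal V_l$. We say that it *shifts degree by at most $j$*. Multiplication by $f_j$ is an example.

(a) We have $\|f_j\|_\infty\le C\langle j\rangle^n\|f_j\|_2$. On the ball this follows from Markov's inequality $\|\nabla f_j\|_\infty\le j^2\|f_j\|_\infty$. On the sphere it is the standard bound for spherical harmonics. Treating each of the $2j+1$ shifts separately gives
$$\Big\|f_j\sum_{k\ge j}g_k\Big\|_{\rho,r}\le C\langle j\rangle^{n+1}e^{\rho j}\|f_j\|_2\|g\|_{\rho,r}.$$
Sum in $j$ by Cauchy–Schwarz. For the remaining terms, exchange $f$ and $g$.

(b) Since $y\cdot\nabla f_k-kf_k\in\mathcal P_{k-1}$, integrating $\operatorname{div}(yf_k^2)$ gives
$$\|f_k\|^2_{L^2(\partial B)}=(n+2k)\|f_k\|^2_{L^2(B)}. \tag{9}$$
For $l<k$ we have $\langle\partial_if_k,g_l\rangle=\int_{\partial B}y_if_kg_l$. Hence
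$$\|(\partial_if_k)_l\|_2\le(n+2k)\|f_k\|_2. \tag{10}$$
Neither differentiation nor restriction raises degree, and lowering the degree by $j$ gains a factor $e^{-\rho j}$. Summing in $j$ gives the first two bounds, with constants independent of $r$. For the last bound, use $\|\nabla f_k\|_{\rho,r}\le C\langle k\rangle^{3/2}\|f_k\|_{\rho,r}$, the analogous bound for the trace, and Cauchy–Schwarz.

(c) The chords are $y_n^2\le1-|y'|^2$. Integrating monomials shows that averaging preserves $\mathcal P_k$ and that $S,T$ map it into $\mathcal P_{k+1}$. These operators are bounded on $L^2$, averaging is self-adjoint, and $S^*=-T$. So they shift degree by at most one, and are bounded on $E^r_\rho$.

The map $g\mapsto\nabla_\delta\cdot\nabla_\delta((1-|y|^2)g)$ is injective from $\mathcal P_{k-1}$ to itself, hence bijective. Thus $Q$ preserves $\mathcal P_k^n$. Being self-adjoint, it preserves every $\mathcal V_k^n$.

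Finally, $\mathcal E^*F=(\mathsf dy)\cdot PF|_{\partial B}$. So $\mathcal E\mathcal P_{k+1}\subset\mathcal P_k^n$ and $\mathcal E^*\mathcal P^n_{k-1}\subset\mathcal P_k$. Therefore $\mathcal E\mathcal V_{k+1}\subset\mathcal V_k^n$, with norm at most $(n+2k)^{1/2}$ by (9).

(d) The operator $\mathcal L=-\operatorname{div}((I-y\otimes y)\nabla)$ is symmetric on $C^2(\bar B)$ and equals $k(k+n)$ on $\mathcal V_k$. This gives the first inequality; on the sphere use the spherical Laplacian. The second follows from (b) and the bound on $\|f_j\|_\infty$.

For holomorphic $f$ bounded by one, Cauchy's estimates give $\|\mathcal L^jf\|_2\le (Cj)^{2j}$. Taking $j$ to be a small multiple of $k$ gives exponential decay of $\|f_k\|_2$. Conversely, iterating (b) gives $\|\partial^\beta f\|_\infty\le C_\rho^{|\beta|+1}|\beta|!\,\|f\|_{\rho,0}$. ∎

The solution of $\nabla_\delta\cdot(\Gamma\nabla_\delta q)=g+\nabla_\delta\cdot F$, $q|_{\partial B}=0$, is given by
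$$\nabla_\delta q=(Q\Gamma Q+P)^{-1}Q(F+e_nTg),\qquad q=S\partial_nq. \tag{11}$$
If $\Gamma$ is a constant positive definite matrix, this inverse commutes with $\Lambda$ and is bounded independently of $\delta$. For nearby $\Gamma$ it is given by a Neumann series.

### Space-time norms

Given an interval $I\subset[0,1]$ and a radius function $\varrho:I\to(0,1]$, set
$$\|f\|_{\mathcal Y^r}=\sup_I\|f(s)\|_{\varrho(s),r-1/2}+\Big(\int_I\|f(s)\|^2_{\varrho(s),r}\,ds\Big)^{1/2}.$$
By Lemma 2(a), $\mathcal Y^r$ is an algebra for $r\ge n+3$, with uniform constants. **Fix $m=n+4$.**

Suppose $\varrho$ decreases linearly at rate $\mu$ away from an endpoint $s_1$, and let $\mathcal If=\int_{s_1}^sf$. On the eigenspace $\Lambda=\lambda$, the weight turns $\mathcal I$ into one-sided convolution with $e^{-\mu\lambda|s|}$. Young's inequality gives
$$\|\mathcal If\|_{\mathcal Y^{r+1}}\le(\mu^{-1}+\mu^{-1/2})\|f\|_{L^2E^r_\varrho}. \tag{12}$$

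### Regular expressions

Call an expression *regular* if it is built from finitely many of the following: sums, products, bounded functions of $s$, pointwise analytic functions, averaging, $S$, $T$, and the solver (11).

We evaluate such expressions only near the affine solution. There the arguments of the analytic functions, and $\Gamma$, are independent of $y$ and stay in compact subsets of their domains. Power series and Neumann series then give:

> **(R)** A regular expression is bounded and holomorphic on a ball of fixed radius about the affine values, in complexified $E^r_\rho$ or $\mathcal Y^r$, $r\ge n+3$. The radius and the bound do not depend on $s$, $\rho$, $\varrho$ or $I$.

In particular, $q$ and $\mathcal F$ are regular in $(N,\nabla U)$. No negative power of $\delta$ occurs in them.

## 4. A regular system at $t=\infty$

We look for charts of the form
$$\Phi=\gamma(s,y')+\delta\zeta(s,y),\qquad\text{so that}\qquad N=(\nabla'\gamma+\delta\nabla'\zeta,\ \partial_n\zeta).$$
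Let $G=\nabla'\gamma$, and define $\nu$ by $\nu\cdot x=\det(G,x)$. Set
$$G^+=(G^TG)^{-1}G^T,\qquad \nu^+=\nu/|\nu|^2,\qquad Z=U-\delta'\zeta.$$
Then $GG^++\nu^+\otimes\nu=I$. Also
$$\operatorname{cof}\nabla\Phi=\nu\otimes e_n+\delta\Theta,$$
with $\Theta$ polynomial in $(\delta,\nabla\gamma,\nabla\zeta)$. Since $J=(\nu+\delta\Theta e_n)\cdot\partial_n\zeta$, we obtain
$$\kappa=\nu\cdot\partial_nZ+\delta R,\qquad R:=\Theta:\nabla U-\delta'\,\Theta e_n\cdot\partial_n\zeta. \tag{13}$$

Choose the label velocity
$$v=(\partial_n\Psi,\ -\nabla'\!\cdot\Psi),\qquad \Psi=G^+SZ.$$
It is divergence free. It is tangent to $\partial B$ because $\Psi$ vanishes there. The system for $z=(\gamma,\zeta,U)$ is
$$\partial_s\gamma=\bar Z,\qquad D\zeta=-\nu^+TR,\qquad DU=\mathcal F. \tag{14}$$

**Lemma 3.** Let $z$ solve (14), stay near affine values, and be bounded in $E^m_\rho$ for some $\rho>0$. If $\kappa$ vanishes at one time, possibly $s=0$, then $z$ defines a chart.

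*Proof.* The horizontal part of $v$ is $G^+(Z-\bar Z)$. Since $T\partial_nf=f-\bar f$, (13) gives
$$D\Phi=\bar Z+GG^+(Z-\bar Z)+\delta'\zeta-\delta\nu^+TR=U-b,\qquad b:=\nu^+T\kappa.$$
Now $\operatorname{cof}\nabla\Phi:\nabla b=\kappa+\delta\Theta:\nabla b$. So (6) yields $DJ=-\Theta:\nabla b$ and
$$\partial_s\kappa=-v\cdot\nabla\kappa-{\det}''(\nabla\Phi)[\nabla U,\nabla b]+\delta'\Theta:\nabla b.$$
This equation is linear and homogeneous in $\kappa$, has no singular coefficient, and loses one derivative. On a short interval, let $\varrho$ fall from $\rho/2$ to $\rho/4$. Then $\mu$ is large, and (12) forces $\kappa=0$. Repeat on successive intervals. ∎

### The affine chart

Rotate the labels so that $\mathcal A(0)e_n=0$. On linear functions of $y$, (14) is a smooth ODE, including at $s=0$. Indeed, $v$ is then an infinitesimal rotation. Also $q$ is a multiple of $1-|y|^2$, whose coefficient has denominator $\operatorname{tr}(\mathsf d\Gamma\mathsf d)>0$.

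Solve this ODE on a short interval $[0,s_*]$ with
$$\gamma(0)=\mathcal A(0)y,\qquad \zeta(0)=\nu^+y_n,\qquad U(0)=\mathcal A'(0)y.$$
Initially $J=1$ and $\kappa=0$. By Lemma 3 and uniqueness for (3), the solution $z^\circ$ is a chart for $\mathcal A$.

Given $s_0\in(0,s_*]$, we can *switch at $s_0$*: use $z^\circ$ on $[0,s_0]$ and continue with $v=0$ on $[s_0,1]$. After a constant rotation of the labels of $A$, this chart is $\Phi^\circ=\mathcal A(s)y$ on $[s_0,1]$. Such a rotation preserves our norms.

A superscript $\circ$ denotes affine values. The matrices $N^\circ$, $(N^\circ)^{-1}$ and $\partial_sN^\circ$ are bounded.

**Lemma 4.** Suppose a chart on $(0,1]$ has $\Phi,U,v,N,q,\mathcal F$ within $C\varepsilon$ of their affine values in $C^{r+1}$, uniformly in $s$. If $\varepsilon$ is small, conclusions 1–3 hold.

*Proof.* The map $(y',\delta y_n)\mapsto\Phi(s,y)$ is defined on a convex set. Its derivative $N$ is uniformly close to the constant invertible matrix $N^\circ(s)$. Hence it is an embedding.

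Start the flows $\chi,\chi^\circ$ at the identity at $s=1$. They are $O(\varepsilon)$-close in $C^r$, which gives 1 and 2. Since $W_{ss}=\mathcal F\circ\chi$ is bounded, $W=W_0+sW_1+O(s^2)$.

Finally, $|\partial_n\Phi|\le C\delta$, and $y'\mapsto\Phi(s,y',0)$ is an embedding, including at $s=0$. This gives 3. ∎

### Solving up to $s=0$

In norms of $z$, the component $\gamma$ is always measured with one extra power of $\Lambda$. For $\rho\le\frac12$ we absorb constants into powers of $\rho^{-1}$. The letter $K$ denotes exponents independent of $\rho$, which may increase from line to line.

**Proposition 5.** There are $\varepsilon_0,K_0>0$, with $2^{-K_0}\le s_*$, having the following property. Let $0<\rho\le\frac12$ and $s_0=\rho^{K_0}$. Let $z$ solve (14) on $[0,s_0]$ with
$$\sup_s\|z-z^\circ\|_{\rho,m+4}\le\varepsilon_0.$$
Change its value at either endpoint by $z_1$, where $\iota:=\|z_1\|_{\rho,m+1}\le\rho^{K_0}$. Then (14) has a solution $\tilde z$ on $[0,s_0]$ with the new value, and
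$$\sup_s\big\|(\tilde z-z,\ \partial_s(\tilde z-z),\ \tilde v-v)\big\|_{\rho/2,m-1}\le\rho^{-K_0}\iota.$$

*Proof.* For now let $s_0\le s_*$ be arbitrary. Let $\varrho$ fall linearly from $\rho$ to $\rho/2$ away from the chosen endpoint, so that $\mu=\rho/(2s_0)$. Write (14) as $\partial_sz=\mathcal G(z)$.

We count derivatives. If $\gamma\in\mathcal Y^{m+2}$ and $\zeta,U\in\mathcal Y^{m+1}$, then
$$G,\ \Psi,\ \bar Z\in\mathcal Y^{m+1},\qquad v,\ N,\ \nabla\zeta,\ \nabla U,\ R,\ \mathcal F\in\mathcal Y^m.$$
So $\mathcal G$ loses one derivative.

By the uniform bound in Lemma 2(b), the first derivatives of $z$ are within $C\varepsilon_0$ of their affine values. By (R) and the other bound in Lemma 2(b), the map $h\mapsto\mathcal G(z+h)$ is holomorphic from the ball of radius $\rho^K$ in $\mathcal Y^{m+1}$ into $\mathcal Y^m$, and is bounded by $\rho^{-K}$. Here $K$ is independent of $s_0$. On the half ball its Lipschitz constant is at most $C\rho^{-2K}$.

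By (12), the map
$$h\longmapsto z_1+\mathcal I\big(\mathcal G(z+h)-\mathcal G(z)\big)$$
is a contraction of the half ball when $s_0=\rho^{K_0}$ and $K_0$ is large. Its fixed point has norm at most $C\iota$. The Lipschitz bounds for $\mathcal G$ and $v$ give the remaining estimates. ∎

## 5. Proofs of Theorems A and C

**Lemma 6.** Fix $s_0\in(0,1)$ and $\rho\in(0,1]$. At either endpoint of $[s_0,1]$, prescribe $(\Phi,U)$ with $\kappa=0$, within $\varepsilon$ of $(\mathcal Ay,\mathcal A'y)$ in $E^{m+1}_\rho$. If $\varepsilon$ is small, there is a chart on $[s_0,1]$ with these data and $v=0$, within $C\varepsilon$ of the affine one in $E^m_{\rho/2}$. The constants may depend on $s_0$ and $\rho$.

*Proof.* Let $\varrho$ fall linearly from $\rho$ to $\rho/2$, at rate $\mu$. With $\xi=\Phi-\mathcal Ay$, the equations are
$$\xi_s=\omega,\qquad \omega_s=\mathcal L_1\xi+\mathcal L_0\omega+f(\xi,\omega).$$
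By (R), $\mathcal L_1$ loses one derivative, and $f:\mathcal Y^{m+1}\to\mathcal Y^m$ is holomorphic near zero and vanishes there to second order.

The operator $\mathcal L_0$ loses no derivative. Its source in (5) is $2\det''(\mathcal A)[\mathcal A',\nabla\omega]$. This is the $\nabla_\delta$-divergence of a constant matrix times $\omega$, so (11) applies.

Give $L^2E^r_\varrho$ the extra weight $e^{-\beta|s-s_1|}$, where $s_1$ is the initial endpoint. On the eigenspace $\Lambda=\lambda$, the norm of $\mathcal I$ is now at most $(\mu\lambda+\beta)^{-1}$. Hence $\mathcal I\mathcal L_1\mathcal I+\mathcal I\mathcal L_0$ has norm at most $C/(\mu\beta)+C/\beta$ on $L^2E^{m+1}_\varrho$.

For large $\beta$, a Neumann series therefore solves the linear problem with prescribed $f\in\mathcal Y^m$. By (12) the solution is bounded in $\mathcal Y^{m+1}$. A contraction handles the quadratic term. Finally, (6) with $b=0$ gives $\kappa_s=-n\kappa/s$, so $\kappa=0$. ∎

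**Proof of Theorem A.** By Lemma 2(d), the data are $O(\varepsilon)$-close to affine in $E^{m+1}_{\rho}$, for some $\rho\in(0,1]$ determined by the neighbourhood. They satisfy $\kappa=0$ because the velocity is divergence free.

Switch the affine chart at $s_0=(\rho/4)^{K_0}$. Lemma 6 solves the equations on $[s_0,1]$. At $s_0$ set
$$z=z^\circ+\big(0,\ (\Phi-\Phi^\circ)/\delta,\ U-U^\circ\big).$$
The perturbation is $O(\varepsilon)$ in $E^{m+1}_{\rho/4}$, since $s_0$ is fixed. Proposition 5 and Lemma 3 continue the chart to $s=0$. By (R) and Lemma 2(d), Lemma 4 applies. ∎

**Proof of Theorem C.** After rotating the parameter, $\gamma^\circ$ is the value at $s=0$ of the affine chart. At $s=0$ take the given $\gamma$, take $\zeta=\zeta^\circ$, and define $U$ by
$$G^TU=(G^\circ)^TU^\circ,\qquad \nu\cdot U=\nu^\circ\cdot U^\circ.$$
These data are $O(\varepsilon)$-close to $z^\circ(0)$ in an analytic norm. At $s=0$ we have $\kappa=\partial_n(\nu\cdot U)=0$.

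Apply Proposition 5 from $s=0$, then Lemma 3, then Lemma 6 up to $s=1$, and finally Lemma 4. The limit shape is the image of $\gamma$. At $s=0$ the form $U\cdot d\Phi$ equals its affine value, so (8) gives the assertion about vorticity. ∎

## 6. Proof of Theorem B

Assume that $A$ is irrotational, and switch the affine chart at $s_*$.

The plan is as follows. We add to the data a band of frequencies at most $\rho^{-1}$. An energy estimate shows that its effect grows only like a power of $1/s$, while its analytic radius stays at least $\rho s^\alpha$, with $\alpha$ small. Once $s$ is a sufficiently high power of $\rho$, Proposition 5 takes over. The total cost is a fixed power of $\rho^{-1}$, which finitely many derivatives of the data can pay for.

Let $\nabla_x=(\nabla\Phi)^{-T}\nabla$ and $L=\nabla U(\nabla\Phi)^{-1}$. The matrix $I-sL$ is $t$ times the physical velocity gradient. So a chart is irrotational exactly when $L$ is symmetric, and always $\operatorname{tr}L=n/s$. By (8), an irrotational chart has a potential $\theta$ with
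$$U=\nabla_x\theta,\qquad D\theta=\tfrac12|U|^2-\delta q.$$

For $0<\rho\le\frac14$ put
$$s_\rho=\rho^{3K_0},\qquad \alpha=\frac1{3K_0},\qquad \varrho(s)=\rho s^\alpha.$$
Thus $\varrho\ge\rho^2$ on $[s_\rho,1]$. The spaces $\mathcal Y^r$ in this section use this interval and this radius.

Call an irrotational chart on $(0,1]$ **$\rho$-admissible** if:

* $\Phi,U$ are continuous and piecewise $C^1$ in $s$, and $v$ is piecewise continuous;
* on $[0,s_\rho]$ it comes from a solution $z$ of (14);
* the list $Y=(\Phi,U,v,N,\partial_sN,z)$, with $z$ included only on $[0,s_\rho]$, satisfies
$$\sup_s\|Y-Y^\circ\|_{\rho,m_2}\le\varepsilon_1. \tag{15}$$

We first fix $m_2$ large and then $\varepsilon_1\le\varepsilon_0$ small, as required in Lemmas 8 and 9. Neither depends on $\rho$.

**Proposition 7.** There is $K_1$ with the following property. Take a $\rho$-admissible chart, and change $\Phi(1)$ and $\theta(1)|_{\partial B}$ by functions of total size $\iota\le\rho^{K_1}$ in $E^{m+1}_\rho$. Then there is an irrotational chart with the new data. It satisfies the first two conditions of $\rho^4$-admissibility, and
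$$\sup_s\|\tilde Y-Y\|_{\rho^4,m_2}\le\rho^{-K_1}\iota.$$

### 6.1 The coefficients

Set $\Xi=\mathsf d(\nabla v)^T\mathsf d^{-1}-\mathsf d'\mathsf d^{-1}$. Direct differentiation gives
$$\nabla_\delta D=(D+\Xi)\nabla_\delta,\qquad D(\nabla_\delta\cdot F)=\nabla_\delta\cdot(DF-\Xi^TF), \tag{16}$$
$$DN=(L-n/s)N-N\Xi^T. \tag{17}$$
Since $D$ preserves vanishing on $\partial B$, (16) implies $PDQ=-P\Xi Q$ and $QDP=Q\Xi^TP$. Consequently
$$[D,P]=Q\Xi^TP+P\Xi Q,\qquad D\mathcal E\psi=\mathcal ED\psi+(Q\Xi^T-P\Xi)\mathcal E\psi. \tag{18}$$
Define the normalized pressure and Taylor coefficient by
$$\hat q=s^{2-n}q,\qquad a=-J^{-1}y\cdot\nabla\hat q\,\big|_{\partial B}.$$

**Lemma 8.** Let $m_1=m+n+7$. If $m_2$ is large and $\varepsilon_1$ is small, every $\rho$-admissible chart satisfies, uniformly in $s$ and $\rho$,
$$\|\Gamma-\Gamma^\circ\|_{\rho,m_1}+\|a-a^\circ\|_{\rho,m_1}\le C\varepsilon_1,\qquad \|(sL,\ s\Xi,\ sD\Gamma,\ sDa)\|_{\rho,m_1}\le C.$$
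Moreover $a^\circ$ depends only on $s$, and $0<c\le a^\circ\le C$.

*Proof.* We use only the $\rho$-uniform bounds in Lemma 2(b). Each use costs three derivatives, and $m_2$ is chosen to cover the finitely many uses.

Let $\mathbf n$ be the unit normal to $\partial_1\Phi,\dots,\partial_{n-1}\Phi$. The matrix $L_0=L-(n/s)\,\mathbf n\otimes\mathbf n$ is symmetric and traceless, and $L_0\partial_i\Phi=\partial_iU$ for $i<n$. A symmetric traceless matrix is determined by its action on a hyperplane. So $L_0$ is a regular function of $(N,\nabla U)$, and so is
$$sL=n\,\mathbf n\otimes\mathbf n+sL_0.$$
Now (15) and (17) give the bounds on $\Gamma$, $sL$, $sD\Gamma$ and $s\Xi$.

Equation (5) becomes
$$\nabla_\delta\cdot(\Gamma\nabla_\delta\hat q)=g,\qquad g:=-J|sL-I|^2.$$
Hence $\hat q$ is regular in $(N,\nabla U)$, which gives the bound on $a-a^\circ$. For the affine chart,
$$a^\circ=|sL^\circ-I|^2/\operatorname{tr}(\mathsf d\Gamma^\circ\mathsf d).$$
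The denominator is comparable to one. The numerator is positive for $s>0$ because $\dot A\ne0$, and it tends to $n^2-n$ as $s\to0$.

Finally, $D\hat q$ vanishes on $\partial B$, and by (16)
$$\nabla_\delta\cdot(\Gamma\nabla_\delta D\hat q)=Dg-\nabla_\delta\cdot\big((D\Gamma-\Gamma\Xi-\Xi^T\Gamma)\nabla_\delta\hat q\big).$$
Here $Dg$ is bounded, since $DN$ and $D\nabla U=\nabla\mathcal F-\nabla U\nabla v$ are. Formula (11) bounds $sD\hat q$, and therefore $sDa$. ∎

### 6.2 A linear estimate

Let $\mathcal H$ be a finite sum of copies of $L^2(B)$ and $L^2(\partial B)$. For an operator $\mathcal O$ on $\mathcal H$, let $\mathcal O_l$ be the part that shifts the eigenvalue of $\Lambda$ by $l$. Define
$$|\mathcal O|_j=\sum_{l\in\mathbb Z}e^{\rho|l|}\langle l\rangle^{m+5-j}\|\mathcal O_l\Lambda^{-j}\|,\qquad j=0,1.$$
The norm $|\cdot|_0$ is submultiplicative, and $|\Lambda^{1/2}\mathcal O|_1\le|\mathcal O|_0$. For a function $f$ and a divergence-free tangent field $v$,
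$$|f|_0\le C\|f\|_{\rho,m_1},\qquad |v\cdot\nabla|_1\le C\|v\|_{\rho,m_1}. \tag{19}$$

The first bound follows as in Lemma 2(a). For the second, use the operators $P,\mathcal E$ with $\delta=1$. The conditions on $v$ read $Pv=v$ and $\mathcal E^*v=0$. By Lemma 2(c), every component $v_j$ is then divergence free and tangent.

Integration by parts shows that $v_j\cdot\nabla$ shifts degree by at most $j+1$, on both the ball and the sphere. On the ball, only the components of $\nabla f_k$ of degree at least $k-2j-1$ can therefore contribute to $v_j\cdot\nabla f_k$. So (10) gives
$$\|v_j\cdot\nabla f_k\|_2\le C\langle j\rangle\langle k\rangle\|v_j\|_\infty\|f_k\|_2.$$
On the sphere this inequality is immediate. Summation proves (19).

**Lemma 9.** Let $D$ come from a $\rho$-admissible chart. Consider
$$sD\mathbf u=\mathcal K\mathbf u+\mathcal B\mathbf u+g\qquad\text{on }[s_\rho,1].$$
Suppose $\mathcal M(s)$ is self-adjoint and $\mathcal M\mathcal K$ is skew-symmetric. Suppose also that there are $\mathcal M^\circ\ge c>0$ and $\mathcal K^\circ$, both commuting with $\Lambda$, such that
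$$\|[sD,\mathcal M]\|+|\mathcal M|_0+|\mathcal B|_0+|\mathcal K|_1\le C,\qquad |\mathcal M-\mathcal M^\circ|_0+|\mathcal K-\mathcal K^\circ|_1\le C\varepsilon_1.$$
If $\varepsilon_1$ is small, independently of $\rho$, then for $2\le r\le m+1$ the problem with data at $s=1$ has a unique solution in $\mathcal Y^r$. It satisfies
$$\|\mathbf u\|_{\mathcal Y^r}\le\rho^{-K}\big(\|\mathbf u(1)\|_{\rho,r-1/2}+\|g\|_{\mathcal Y^{r-1}}\big).$$

*Proof.* Let $\mathcal W=\mathcal W(\Lambda)=e^{\varrho\Lambda}\Lambda^{r-1/2}$ and $V=\mathcal W\mathbf u$. The infinitesimal rotation $v^\circ\cdot\nabla$ commutes with $\Lambda$. Hence
$$sDV=\alpha\varrho\Lambda V+\mathcal KV+\mathcal RV+\mathcal W\mathcal B\mathcal W^{-1}V+\mathcal Wg, \tag{20}$$
where
$$\mathcal R=\mathcal W\mathcal O\mathcal W^{-1}-\mathcal O,\qquad \mathcal O=\mathcal K-\mathcal K^\circ-s(v-v^\circ)\cdot\nabla.$$
By (19), $|\mathcal O|_1\le C\varepsilon_1$. For $\lambda,\lambda+l\ge1$, the inequality $|e^x-1|\le|x|e^{|x|}$ gives
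$$\Big|\frac{\mathcal W(\lambda+l)}{\mathcal W(\lambda)}-1\Big|\le Ce^{\rho|l|}\langle l\rangle^{r+3/2}(\varrho+\lambda^{-1}).$$
Summing over shifts, we get
$$\big\|(1+\varrho\Lambda)^{-1/2}\,\mathcal R\,(1+\varrho\Lambda)^{-1/2}\big\|\le C\varepsilon_1.$$

The $|\cdot|_0$ bounds show that $\mathcal W\mathcal B\mathcal W^{-1}$ is bounded. They also control the conjugates of $\mathcal M$ and $\mathcal M-\mathcal M^\circ$ by $\Lambda^{1/2}$ and by $(1+\varrho\Lambda)^{1/2}$. Thus
$$|\langle\mathcal RV,\mathcal MV\rangle|\le C\varepsilon_1\big(\|V\|^2+\varrho\|\Lambda^{1/2}V\|^2\big),\qquad \langle\Lambda V,\mathcal MV\rangle\ge\tfrac c2\|\Lambda^{1/2}V\|^2.$$

Let $\mathsf E=\langle\mathcal MV,V\rangle\simeq\|V\|^2$. The operator $v\cdot\nabla$ is skew up to a bounded multiplier, and $[sD,\mathcal M]$ is bounded. So
$$s\mathsf E'=2\langle sDV,\mathcal MV\rangle+O(\mathsf E).$$
Insert (20). The term with $\mathcal K$ vanishes. Choosing $\varepsilon_1$ small compared with $\alpha$, we obtain
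$$-s\mathsf E'+c'\varrho\|\Lambda^{1/2}V\|^2\le C\mathsf E+C\varrho^{-1}\|\Lambda^{-1/2}\mathcal Wg\|^2.$$
Integrate from $1$ down to $s_\rho$. The Gronwall factor is $s_\rho^{-C}$, and $\varrho\ge\rho^2$. This proves the estimate for smooth $V$. By density it holds for all $V$ with $\Lambda^{1/2}V$ and $\Lambda^{-1/2}\partial_sV$ in $L^2(I;\mathcal H)$.

For existence, add $\mu\Lambda V$ to the right side of (20). The estimate persists for all $\mu\ge0$. For large $\mu$, a Neumann series as in (12) solves the problem, since all the other operators have order at most one. The method of continuity gives solvability for $\mu=0$. ∎

The case $\mathcal K=0$, $\mathcal M=1$ covers transport equations.

### 6.3 Proof of Proposition 7

**Step 1: equations on $[s_\rho,1]$.** Keep $v$ unchanged, and write
$$\tilde\Phi=\Phi+\xi,\qquad \tilde\theta=\theta+U\cdot\xi+\phi,\qquad \psi=\phi|_{\partial B}.$$
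Then $\tilde U=(\nabla\tilde\Phi)^{-T}\nabla\tilde\theta=U+\omega$, where
$$\omega=\delta^{-1}\tilde N^{-T}\big(\nabla_\delta\phi+\mathsf d(\nabla U)^T\xi\big).$$
The constraint $\tilde\kappa=0$ is the Dirichlet problem
$$\nabla_\delta\cdot\Big(\tilde\Gamma\big(\nabla_\delta\phi+\mathsf d(\nabla U)^T\xi\big)\Big)=\delta\big(\delta'\tilde J-\operatorname{cof}\nabla\tilde\Phi:\nabla U\big),\qquad \phi|_{\partial B}=\psi. \tag{21}$$
It determines $\omega$ from $(\xi,\psi)$.

Subtract $\mathcal E\psi$ from $\nabla_\delta\phi$ and use (11). This shows that $\delta\omega$ is regular in $(\xi,\tilde N,\mathcal E\psi,\nabla U)$. Also $\tilde N=N+\delta^{-1}(\nabla\xi)\mathsf d$, and $\delta\ge\rho^{3nK_0}$. Therefore
$$\omega:\ \mathcal Y^{m+1}(B)\times\mathcal Y^{m+1/2}(\partial B)\longrightarrow\mathcal Y^m(B) \tag{22}$$
is holomorphic on a ball of radius $\rho^K$, is bounded there by $\rho^{-K}$, and vanishes at zero.

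We solve
$$D\xi=\omega\ \text{ in }B,\qquad D\psi=-\mathcal F\cdot\xi+\tfrac12\,\omega\cdot\omega\ \text{ on }\partial B. \tag{23}$$
The second equation says that $\delta\tilde q:=\frac12|\tilde U|^2-D\tilde\theta$ vanishes on $\partial B$. Taking the gradient of this definition gives $D\tilde U=-\tilde N^{-T}\nabla_\delta\tilde q$. So a solution of (23) gives an irrotational chart. The prescribed changes of the data give $\xi(1)$ and $\psi(1)$ of size $O(\iota)$ in $E^{m+1}_\rho$.

**Step 2: linearization.** To first order, $\omega=L\xi+\nabla_x\phi$. The first variation of $\operatorname{tr}\tilde L$ is
$$\operatorname{div}_x\omega-\operatorname{tr}(L\nabla_x\xi)=\Delta_x\phi+\xi\cdot\nabla_x\operatorname{tr}L=\Delta_x\phi.$$
Thus the linearization of (21) is $\nabla_\delta\cdot(\Gamma\nabla_\delta\phi)=0$. The field $F=\Gamma\nabla_\delta\phi$ then satisfies $PF=F$ and $P\Gamma^{-1}F=\mathcal E\psi$. Hence
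$$F=H\mathcal E\psi,\qquad H:=(P\Gamma^{-1}P+Q)^{-1}.$$
The operator $H$ is positive and self-adjoint, and it commutes with $P$. Introduce
$$w=s^{1-n}\mathcal E\psi,\qquad \eta=J\,(\mathsf dy)\cdot N^{-1}\xi\,\big|_{\partial B}.$$
Since $\nabla q$ is normal to $\partial B$, we have $\mathcal F\cdot\xi=s^{n-2}a\eta$ there. So (23) reads
$$D\xi=L\xi+(sJ)^{-1}NHw+f,\qquad D\psi=-s^{n-2}a\eta+h. \tag{24}$$
Here $f$ is $\omega$ minus its linear part, and $h=\frac12\omega\cdot\omega|_{\partial B}$. By (22) and Lemma 2(b), the map
$$(\xi,\psi)\longmapsto(f,h)\in\mathcal Y^m\times\mathcal Y^{m-1/2}$$
is holomorphic on a ball of radius $\rho^K$, is bounded by $\rho^{-K}$, and vanishes to second order at zero.

**Step 3: solving (24) for given $f,h$.** By (18),
$$sDw=-\mathcal E(a\eta)+\big(1-n+sQ\Xi^T-sP\Xi\big)w+s^{2-n}\mathcal Eh. \tag{25}$$
To differentiate $\eta=\delta J\,y\cdot(\nabla\Phi)^{-1}\xi$, use $DJ=0$ and
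$$D(\nabla\Phi)^{-1}=(\nabla v)(\nabla\Phi)^{-1}-(\nabla\Phi)^{-1}L.$$
Tangency of $v$ gives $\nabla(y\cdot v)=\big(y\cdot(\nabla v)y\big)\,y$ on $\partial B$. We obtain
$$sD\eta=\mathcal E^*Hw+\big(n+s\,y\cdot(\nabla v)y\big)\eta+sJ(\mathsf dy)\cdot N^{-1}f. \tag{26}$$

Regard (25)–(26) as a system for independent unknowns $(w,\eta)\in L^2(B)^n\oplus L^2(\partial B)$. Take
$$\mathcal K(w,\eta)=(-\mathcal E(a\eta),\ \mathcal E^*Hw),\qquad \mathcal M=\operatorname{diag}(H,a).$$
We check the hypotheses of Lemma 9.

* $\mathcal{MK}$ is skew-symmetric by inspection.
* The affine versions of $\mathcal M$ and $\mathcal K$ commute with $\Lambda$, by Lemma 2(c), and $\mathcal M^\circ\ge c$.
* Lemma 8, (19) and a Neumann series give $|H-H^\circ|_0+|a-a^\circ|_0\le C\varepsilon_1$. With Lemma 2(c), this gives the bounds on $\mathcal M$ and $\mathcal K$. Lemma 8 also bounds the zeroth-order terms.
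* By (18) and Lemma 8, $[sD,P]$ is bounded. Hence so is $[sD,H]=-H[sD,H^{-1}]H$. Finally, $sDa$ is bounded.

The forcing in (25)–(26) lies in $\mathcal Y^{m-1}$. So Lemma 9 gives $(w,\eta)\in\mathcal Y^m$, with the initial values determined by $\xi(1)$ and $\psi(1)$.

With these $w,\eta$ as sources, solve the two transport equations (24), again by Lemma 9. This gives $\xi\in\mathcal Y^{m+1}$ and $\psi\in\mathcal Y^{m+1/2}$.

The difference $w-s^{1-n}\mathcal E\psi$ solves a homogeneous transport equation with a bounded zeroth-order term and zero data, so it vanishes. In particular $Pw=w$. The same argument then shows that $\eta=J(\mathsf dy)\cdot N^{-1}\xi$ on $\partial B$. We have therefore solved (24), with
$$\|\xi\|_{\mathcal Y^{m+1}}+\|\psi\|_{\mathcal Y^{m+1/2}}\le\rho^{-K}\big(\iota+\|f\|_{\mathcal Y^m}+\|h\|_{\mathcal Y^{m-1/2}}\big).$$

**Step 4: the nonlinear problem.** By Cauchy's estimates, $(f,h)$ has Lipschitz constant at most $\rho^{-K}\tau$ on a ball of radius $\tau\le\rho^{K}$. So, if $K_1$ is large, a contraction solves (23).

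The functions $\xi,\psi,\omega$ are bounded by $\rho^{-K}\iota$ in the spaces of (22). We have $\partial_s\xi=\omega-v\cdot\nabla\xi$, and every negative power of $s$ is bounded by a power of $\rho^{-1}$. Reducing the radius from $\rho^2$ to $\rho^4$ gives the required bound for $\tilde Y-Y$ on $[s_\rho,1]$.

**Step 5: continuation to $s=0$.** At $s=s_\rho$, change $z$ by $(0,\xi/\delta,\omega)$. This change has size at most $\rho^{-K}\iota$ in $E^{m+1}_{\rho^3}$. Since $s_\rho=(\rho^3)^{K_0}$, Proposition 5 applies with radius $\rho^3$, provided $K_1$ is large.

By Lemma 3 and (8), the resulting solution is an irrotational chart. Reducing the radius from $\rho^3/2$ to $\rho^4$ gives the bound for $\tilde Y-Y$ on $[0,s_\rho]$. This proves Proposition 7. ∎

### 6.4 Adding all frequencies

At $s=1$ the data give $\Phi=X$ and $U=X-X_t$, and a potential $\theta$. Normalize $\theta$ and $\theta^\circ$ to vanish at $y=0$, and put
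$$F=\big(\Phi(1)-\Phi^\circ(1),\ (\theta(1)-\theta^\circ(1))|_{\partial B}\big).$$
For even $M$, Lemma 2(d) gives $\|F\|_{0,M}\le C\varepsilon$.

Let $\rho_0=\frac14$ and $\rho_{j+1}=\rho_j^4$. Let $F^{(0)}$ be the part of $F$ with $\Lambda\le4$. For $j\ge1$, let $F^{(j)}$ be the part with $\rho_{j-1}^{-1}<\Lambda\le\rho_j^{-1}$. Then
$$\|F^{(j)}\|_{\rho_j,m+1}\le C\varepsilon\rho_j^{(M-m-1)/4}.$$
Choose $M$ so large that
$$\beta:=\tfrac14(M-m-1)-K_1>4(3r+n+4).$$

Start with the affine chart $Y^0=Y^\circ$. Given a $\rho_j$-admissible chart $Y^j$, add $F^{(j)}$ to its data using Proposition 7. This produces $Y^{j+1}$ with
$$\sup_s\|Y^{j+1}-Y^j\|_{\rho_{j+1},m_2}\le C\varepsilon\rho_j^{\beta}.$$
For small $\varepsilon$, the smallness hypothesis of Proposition 7 holds at every step, and the sum of these increments is less than $\varepsilon_1$. Thus (15) persists and the induction continues.

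By (R), the increments of $q$ and $\mathcal F$ obey the same bound in $E^m_{\rho_{j+1}}$. By Lemma 2(d), passing to $C^{r+1}$ costs at most $C\rho_{j+1}^{-(3r+n+4)}$.

Hence $\Phi^j,U^j,v^j,N^j,q^j,\mathcal F^j$ converge in $C^{r+1}$, uniformly in $s\in(0,1]$. Their limits lie within $C\varepsilon$ of the affine values. Passing to the limit in the time-integrated form of (7) shows that the limit is a chart.

At $s=1$ it has the prescribed $\Phi$. Its potential solves $\Delta_x\theta=n$ with the prescribed boundary values, so it also has the prescribed velocity. Lemma 4 now gives conclusions 1–3.

If the data are $C^\infty$, then $\|F^{(j)}\|_{\rho_j,m+1}$ decays faster than every power of $\rho_j$. The same sequence therefore converges in every $C^k(\bar B)$. This completes the proof of Theorem B. ∎
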